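# ON SELBERG'S AXIOMS FOR DIRICHLET SERIES: DEGREES ABOVE TWO

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

The Dirichlet series of arithmetic all have integral degree, and one would like to know which of their analytic properties is responsible. Selberg [17] singled out four properties of a series $F(s)=\sum a_nn^{-s}$:

(1) Analyticity: for some integer $m\ge 0$, the function $(s-1)^mF(s)$ is entire and has finite order.

(2) Ramanujan hypothesis: $a_n\ll_\epsilon n^\epsilon$ for each $\epsilon>0$.

(3) Functional equation: $\Phi(s)=\overline{\Phi}(1-s)$, where $\overline\Phi(s)=\overline{\Phi(\bar s)}$, $\Phi=\gamma F$ and
$$\gamma(s)=\omega Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j),\qquad |\omega|=1,\quad Q>0,\quad\lambda_j>0,\quad\Re\mu_j\ge0 .$$

(4) Euler product: $a_1=1$ and $\log F(s)=\sum b_nn^{-s}$, with $b_n$ supported on prime powers and $b_n\ll n^\theta$ for some $\theta<1/2$.

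The series having all four form the class $\mathcal S$. The degree is $d=2\sum\lambda_j$. Conrey and Ghosh [4] showed that $\mathcal S$ has no element with $0<d<1$ (see also Richert [16]) and asked whether $d$ is always an integer. Kaczorowski and Perelli classified degree 1 in [8] and excluded $1<d<2$ in [10]. Booker [1] and Oliver [13] proved the corresponding results for positive $L$-data. The exclusion of these two intervals needs no Euler product. It has therefore been conjectured that $d$ is an integer even without (4), and the natural next step would be to exclude $2<d<3$.

We show that there is no such step. Every functional equation of degree $d>2$, whatever its gamma factor and conductor, has infinitely many linearly independent entire solutions with
$$a_n\ll n^{1/d-1/2}$$
(Theorem 3.1). Thus the degrees permitted by (1), (2) and (3) are exactly $0$, $1$ and the real numbers $d\ge2$. Assuming a weak form of Cramér's conjecture on gaps between primes, we show that the degrees permitted by (1), (3) and (4) are the same (Theorem 4.1).

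**Remarks**

(1) We do not obtain (2) and (4) simultaneously, so the question for $\mathcal S$ itself is not decided here. Theorem 3.1 is unconditional but gives no Euler product. Theorem 4.1 is conditional, and gives $|a_n|\le1$ only outside a set of $o(x^{1/2})$ integers $n\le x$.

(2) Theorem 3.1 is false at $d=2$. There Hecke [6] found infinite-dimensional spaces of solutions when the conductor exceeds 4, but for conductor 1 only automorphic solutions exist [11]. Booker, Lee and Zubrilina [2] have shown that, for a given polynomial growth rate, only finitely many series have both the Euler product and the functional equation of a newform of given weight and level.

(3) A solution of (3) is essentially a measure on the $d$-th roots of the integers which is its own Fourier transform. Radchenko and Viazovska [14] treated square roots, and Ramos and Sousa [15] higher roots. The closest earlier work is that of Kulikov, Nazarov and Sodin [12]. They prove uniqueness and interpolation theorems for all sets denser than the square roots, and so explain why $d=2$ should be a threshold for the existence of such measures. Our main problem is the pointwise size of the masses. There is little room, since the exponent $1/d-1/2$ tends to $0$ as $d\to2$.

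(4) To bound the coefficients we expand the solution in oscillating functions, applying Poisson summation and the functional equation alternately. On phases these act as the shift and duality operators of Kaczorowski and Perelli [10]. When $d>2$ the shift always dominates the phase inherited from the previous step, so no stationary point ever degenerates. This resembles an invariant cone in hyperbolic dynamics.

## 2. Definitions.

Fix a gamma factor $\gamma$ of degree $d>2$. We write $e(x)=e^{2\pi ix}$ and
$$K=Q\Big(\frac{2\pi}{d}\Big)^{d/2}\prod_j\lambda_j^{\lambda_j},\qquad v_n=(n/K)^{1/d},\qquad w=\tfrac12+d\big(s-\tfrac12\big),$$
$$\gamma^*(w)=K^{1/2-s}\gamma(s),\qquad Y(w)=\overline{\gamma^*}(1-w)/\gamma^*(w).$$
Then $\gamma^*$ is regular for $\Re w\ge-1/2$. The function $Y$ is regular for $\Re w\le3/2$ and does not depend on $Q$. The next lemma is classical in substance (see [3]).

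**Lemma 2.1.** *There is a function $k(z)=e(z)k_+(z)+e(-z)k_-(z)$ on $(0,\infty)$ such that $z^jk_\pm^{(j)}(z)\ll_j\min(1,z^{1/2})$ for $j\ge0$, and*
$$\int_0^\infty k(z)z^{-w}\,dz=Y(w)\qquad(1<\Re w<3/2).$$

*Proof.* Let $E_\pm(w)=(2\pi)^{w-1}\Gamma(1-w)e^{\pm i\pi(1-w)/2}$ and $\alpha=-2\sum\Im\mu_j$. By Stirling's formula and the choice of $K$, the ratio $Y(w)/E_\pm(w-i\alpha)$ has an asymptotic expansion in powers of $1/w$ as $\Im w\to\pm\infty$ in any vertical strip. In the opposite direction $E_\pm$ is exponentially small. Hence there are constants $c_{j,\pm}$ such that, for every $J$,
$$Y(w)=\sum_\pm\sum_{j<J}c_{j,\pm}E_\pm(w+j-i\alpha)+O(|w|^{1/2-\Re w-J})$$
as $|\Im w|\to\infty$.

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The integral $\int\chi(z)z^{i\alpha-j}e(\pm z)z^{-w}dz$ continues to an entire function, which differs from $E_\pm(w+j-i\alpha)$ by a function decreasing rapidly in vertical strips. Replace the $E_\pm$ above by these entire functions. The remainder is then regular for $\Re w\le3/2$ and obeys the same bound. Invert it on the lines $\Re w=3/2$ and $\Re w=-J/3$, with $J$ large. We find that $Y$ is the transform of
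$$k(z)=\chi(z)\sum_\pm\sum_{j<J}c_{j,\pm}z^{i\alpha-j}e(\pm z)+r_J(z),$$
where $z^jr_J^{(j)}(z)\ll\min(z^{1/2},z^{-J/3})$ for $j\le J/3$. By uniqueness $k$ is independent of $J$.

By Borel's lemma, choose $k_\pm$ supported in $[1,\infty)$ with the termwise differentiable expansions $\sum c_{j,\pm}z^{i\alpha-j}$. What is left of $k$ decreases rapidly at infinity with all its derivatives, and we absorb it into $k_+$. ∎

**Transform:** For a finite complex measure $G$ on $(0,\infty)$ we put
$$\mathcal HG(v)=\int k(uv)\,d\overline G(u).$$
A function $g$ is identified with the measure $g(v)\,dv$, and $\delta_v$ is the unit mass at $v$. Note that $\mathcal H$ is linear only over $\mathbf R$.

**Lemma 2.2.** *Let $G_1,G_2,\dots$ be finite measures. Suppose that, for some $A$, the sum $\sum\int(1+u)^{-A}d|G_i|$ is finite and $\sum\mathcal HG_i$ converges to $g$ in $L^1((1+v)^{-A}dv)$. If*
$$\sum_iG_i+g=\sum_{n\ge1}m_n\delta_{v_n},$$
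*then the Dirichlet series with coefficients $a_n=m_nn^{(d-1)/(2d)}$ is entire and satisfies (1) and (3).*

*Proof.* For $t>0$ let
$$h_t(v)=\frac1{2\pi i}\int_{(c)}\gamma^*(w)e^{(w-1/2)^2}t^{w-1/2}v^{-w}\,dw\qquad(c\ge-1/2).$$
This is bounded and rapidly decreasing in $v$. Taking $c=5/4$, applying Lemma 2.1, and replacing $w$ by $1-w$, we get
$$\int_0^\infty h_t(v)k(uv)\,dv=\overline{h_{1/t}(u)}.$$
Put $I(t)=\sum_i\int h_t\,dG_i$. Then
$$\Theta(t):=\sum_nm_nh_t(v_n)=I(t)+\overline{I(1/t)},$$
so $\Theta(t)=\overline{\Theta(1/t)}$.

The $m_n$ grow at most polynomially, so for large $c$
$$\Theta(t)=\frac{K^{1/(2d)}}{2\pi i}\int_{(c)}\Phi(s)e^{(w-1/2)^2}t^{w-1/2}\,dw\ll e^{O(c^2)}t^{c-1/2}.$$
Thus $\Theta(t)\ll\exp(-c_1\log^2t)$ as $t\to0$, for some $c_1>0$, and by symmetry also as $t\to\infty$. Mellin inversion now shows that $\Phi$ is entire of finite order and satisfies (3). Finally, $1/\gamma$ is entire of order one. ∎

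**Packets:** The letters $U$ and $V$ denote powers of 2. Fix a smooth $\psi\ge0$, supported in $[1,4]$, such that the functions $\psi_U(v)=\psi(v/U)$ sum to 1 on $(0,\infty)$. Since $d>2$, we may also fix $\beta$ with
$$1+d/2<\beta<d.$$
A *packet of scale $U$* is a function
$$f(v)=a(v/U)\,e\big(U^\beta\phi(v/U)\big),$$
where $a$ is smooth and supported in $[1/2,5]$, and $\phi$ is real, smooth and supported in $[1/4,6]$. A family of packets, of any scales, is *bounded* if every derivative of $a$ and of $\phi$ is uniformly bounded.

**Type:** A function $g$ is *of type $A$* if there is a bounded family such that, for all large $U$,
$$\psi_Ug=\sum_ic_if_i,\qquad\sum_i|c_i|\ll U^A,$$
with packets $f_i$ of scale $U$ from that family. This implies $g(v)\ll v^A$ for large $v$.

We close the section with two lemmas on packets.

**Lemma 2.3.** *Let $0\le b\le d/2$. If $g^{(j)}(v)\ll_jv^{A+jb}$ for all $j\ge0$ and large $v$, then $g$ is of type $A+(1+b)/2$.*

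*Proof.* Put $N=U^{1+b}$. The $j$-th derivative of $\psi(y)g(Uy)$ is $O(U^AN^j)$. Expand this function on $[0,8]$ as $\sum c_me(my/8)$. By Cauchy's inequality and Parseval's identity,
$$\sum|c_m|\ll N^{1/2}\Big(\sum|c_m|^2(1+|m|/N)^2\Big)^{1/2}\ll U^AN^{1/2}.$$
Multiply the expansion by a fixed smooth function supported in $[1/2,5]$ and equal to 1 on $[1,4]$. The terms with $|m|\le U^\beta$ become $c_m$ times packets from a bounded family. Since $1+b<\beta$, the sum of the other terms is smaller than any power of $U$, as is each of its derivatives. It is therefore $U^A$ times one more such packet, with $\phi=0$. ∎

**Lemma 2.4.** *Let a bounded family and numbers $\kappa_0>0$, $B\ge1$ be given. There are constants $U_0$, $C$ and a second bounded family with the following property. Suppose that $f$ is a packet of scale $U\ge U_0$ in the first family, $\kappa$ is real with $|\kappa|\ge\kappa_0$, and $V\ge1$. Then*
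$$\psi_V\cdot\mathcal H\big(f(u)e(\kappa u^d)\big)=c_+f_++c_-f_-,$$
*where $f_\pm$ are packets of scale $V$ in the second family, and*
$$|c_\pm|\le\begin{cases}(U/V)^{1/2}&\text{if }C^{-1}V\le|\kappa|U^{d-1}\le CV,\\ (|\kappa|U^d)^{-B}&\text{otherwise.}\end{cases}$$

*Proof.* Put $\Lambda=|\kappa|U^d$. Up to complex conjugation, each of the two terms of $k$ contributes an integral
$$J(v)=U\int a(y,v/V)\,e\big(\Lambda P(y)\mp Uvy\big)\,dy,\qquad P(y)=y^d+\frac{U^\beta}{\kappa U^d}\,\phi(y).$$
For $v\asymp V$ the amplitude has bounded derivatives in both arguments, by Lemma 2.1, and it is supported in $1/2\le y\le5$.

Since $\beta<d$, every derivative of $P(y)-y^d$ tends to 0 uniformly as $U\to\infty$, and this difference vanishes outside $[1/4,6]$. For $U\ge U_0$, therefore, $P'$ is an increasing diffeomorphism of $(0,\infty)$. On any compact subset $P'$ and $P''$ are uniformly bounded above and below by positive constants.

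If the sign in the phase is $+$, or if $UV/\Lambda\notin[C^{-1},C]$, the derivative of the phase is $\gg\Lambda+UV$ in absolute value for $V\le v\le4V$. Repeated integration by parts gives
$$V^jJ^{(j)}(v)\ll_j(\Lambda+UV)^{-B}.$$
So $\psi_VJ$ is an admissible multiple of a packet with zero phase.

In the remaining case put $z=Uv/\Lambda\asymp1$ and $P^*(z)=\max_{y>0}(zy-P(y))$. The stationary point is unique and uniformly nondegenerate. Stationary phase with parameters [7, §7.7] gives
$$J(v)=U\Lambda^{-1/2}a^*(z)\,e\big(-\Lambda P^*(z)\big),$$
where all derivatives of $a^*$ and $P^*$ are uniformly bounded. Here $U\Lambda^{-1/2}\asymp(U/V)^{1/2}$. Moreover $U^{d-1}\ll V$, so that
$$\Lambda\asymp UV\ll V^2\le V^\beta.$$
The new phase is thus small enough for a packet of scale $V$. ∎

## 3. Existence of functions satisfying the Ramanujan hypothesis.

The object of this section is

**Theorem 3.1.** *Let $\gamma$ be any gamma factor of degree $d>2$. There are infinitely many linearly independent entire Dirichlet series which satisfy (1) and (3) with this $\gamma$, and whose coefficients obey*
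$$a_n\ll n^{1/d-1/2}.$$
*If $D\ge2$ is an integer and $Q$ is sufficiently large in terms of $D$ and the other data of $\gamma$, then one such series has $a_1=1$ and $a_n=0$ unless $n\equiv1\pmod D$.*

We first construct solutions of polynomial growth, and then show that they obey the stated bound.

Fix $D\ge2$ and $M>2/(d-2)$. Let $\mathfrak B$ be the real Banach space of continuous complex functions on $[0,\infty)$ with
$$\|g\|=\sup_v|g(v)|(1+v)^{-M}<\infty.$$
We extend such functions by zero to the negative axis. Choose a power of two $\eta$ so small that $2\eta(1+2\eta)^M\sup|k|\le1/2$. Put
$$Z_U=(KU^{d-2})^{1/2},\qquad W_U=UZ_U.$$
Let $U_1$ be the least power of two with $U_1\ge\eta$ and $Z_{U_1}\ge C_0$, where $C_0$ is a large constant independent of $K$. Then $\psi_0=1-\sum_{U\ge U_1}\psi_U$ is supported in $(0,2U_1]$.

Fix a smooth even function $\sigma$, equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Let $P_U$ be the Fourier multiplier $\sigma(\xi/W_U)$ on $\mathbf R$. Suppose that $H$ is supported in $[U/4,16U]$ with $H^{(j)}\ll_jU^{-j}$, and that $|\xi|\le W_U/2$. The Fourier transform of $H(v)e(\xi v)$ decays rapidly at distances beyond $1/U$ from $\xi$, and $UW_U\gg Z_U$. Hence, for all $j$ and $N$,
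$$\frac{d^j}{dv^j}(1-P_U)\big(H(v)e(\xi v)\big)\ll W_U^jZ_U^{-N}(1+|v|/U)^{-N}.\tag{3.1}$$

By Poisson summation we have, as distributions on $(0,\infty)$,
$$\Delta:=\sum_{n\equiv1\,(D)}\frac{D\,\delta_{v_n}}{dKv_n^{d-1}}=\sum_{l\in\mathbf Z}e\Big(\frac{l(Kv^d-1)}D\Big).\tag{3.2}$$
For $g\in\mathfrak B$ and $U\ge U_1$ define
$$f_U=\psi_UP_Ug,\qquad A_U=(\Delta-1)f_U,\qquad B_U=\psi_U(1-P_U)g.$$

**Lemma 3.2.** *Let $G$ be $A_U$ or $B_U$. Its total variation is $O(\|g\|U^{M+1})$. For every $N$,*
$$\mathcal HG(v)\ll\|g\|U^{M+1}Z_U^{-N}\qquad(0<v\le W_U/2).\tag{3.3}$$
*If also $v\ge1$, the $j$-th derivative obeys the same bound multiplied by $U^j$. The implied constants are independent of $K$.*

*Proof.* Since $P_U$ is convolution with a Schwartz function of width $1/W_U$, we have
$$f_U^{(j)}\ll\|g\|U^MW_U^j.$$
The interval $[U,4U]$ contains $O(KU^d)$ points $v_n$, so its $\Delta$-measure is $O(U)$. This gives the first assertion.

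By Lemma 2.1 it remains to bound $\int h(u)e(\xi u)\,dG(u)$ by the right side of (3.3), whenever $h^{(j)}\ll U^{-j}$ and $|\xi|\le W_U/2$. For $B_U$, transfer $1-P_U$ to $\psi_U(u)h(u)e(\xi u)$ and use (3.1). For $A_U$, use (3.2). In the term $l\ne0$ the phase $lKu^d/D+\xi u$ has derivative $\asymp|l|KU^{d-1}=|l|W_UZ_U$ in absolute value. Each integration by parts therefore gains a factor $1/(|l|Z_U)$. ∎

*Proof of Theorem 3.1.* Define a real-linear operator on $\mathfrak B$ by
$$Tg=-\mathcal H(\psi_0g)+\sum_{U\ge U_1}\mathcal H(A_U-B_U).$$
Use (3.3) for $v\le W_U/2$ and the total variation for $v>W_U/2$. The term with index $U$ then has operator norm
$$\ll U^{M+1}Z_U^{-N}+UZ_U^{-M}.\tag{3.4}$$
For large $N$ this is summable over $U$, because $M(d-2)/2>1$. The kernel $k$ is bounded and uniformly continuous, so each term is compact by the Arzelà–Ascoli theorem. Hence $T$ is compact, and the range of $1-T$ has finite codimension.

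Let $\nu$ be a finite combination of the $\delta_{v_n}$ such that $\mathcal H\nu=(1-T)g$ for some $g\in\mathfrak B$. Put
$$G=\nu-\psi_0g+\sum_{U\ge U_1}(A_U-B_U).\tag{3.5}$$
Then $g$ is the termwise transform of $G$. Since $A_U-B_U=\Delta f_U-\psi_Ug$, we have
$$G+g=\nu+\Delta\sum_{U\ge U_1}f_U=:\sum_nm_n\delta_{v_n}.\tag{3.6}$$
Lemma 2.2 now gives an entire series $F$ satisfying (1) and (3).

Among the $\nu$ supported on the $v_n$ with $D\mid n$, those which are admissible form a real subspace of finite codimension. By (3.6) such a $\nu$ can be read off from the coefficients of $F$. This gives infinitely many linearly independent solutions.

If $Q$ is large, then $U_1=\eta>v_1$. The first term of $T$ has norm at most $1/2$, and the sum of (3.4) is less than $1/4$. So $1-T$ is invertible and we may take $\nu=\delta_{v_1}$. This gives the solution described in the last sentence of the theorem.

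It remains to bound the coefficients. From now on the implied constants may depend on $K$, $\nu$ and $g$. In particular $Z_U\asymp U^{(d-2)/2}$ and $W_U\asymp U^{d/2}$.

We claim first that, for large $U$ and all $j,N$,
$$\frac{d^j}{dv^j}(1-P_U)g(v)\ll U^{-N}\qquad(U\le v\le4U).\tag{3.7}$$
Write $g=g^++g^-$, where $g^+$ is the transform of those terms $A_{U'}-B_{U'}$ in (3.5) with $U'>W_U/8$. By Lemma 3.2, $g^+$ and its derivatives are $O(U^{-N})$ on $[U/2,8U]$. By (3.4), $\|g^+\|\ll1$. The rapid decay of the kernel of $P_U$ then gives (3.7) for $g^+$.

The function $g^-$ is the transform of a measure on $(0,W_U/2]$ of total variation $U^{O(1)}$. So it suffices to prove (3.7) for $e(\pm uv)k_\pm(uv)$, uniformly in $u\le W_U/2$. Cut this function off smoothly to $[U/4,16U]$, leaving it unchanged on $[U/2,8U]$. The part removed contributes $O(U^{-N})$, and (3.1) applies to the rest. This proves the claim.

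It follows that $g^{(j)}(v)\ll v^{M+jd/2}$ for large $v$. By Lemma 2.3, $g$ is of some finite type. The heart of the proof is the following implication:
$$g\text{ is of type }A\ge\tfrac12\quad\Longrightarrow\quad g\text{ is of type }A'=\max\Big(\frac12,\frac A{d-1}\Big).\tag{3.8}$$

Suppose that $g$ is of type $A$. By (3.7), for large $U$ the $B_U$ form a bounded family of packets. So $f_U=\psi_Ug-B_U$ is a sum of packets from a bounded family, with $\sum|c_i|\ll U^A$. Choose $U_0$ large enough for this, for (3.7), and for Lemma 2.4 with $\kappa_0=K/D$ and $B=A+2$. Write
$$G=G_0+\sum_{U\ge U_0}A_U.$$
By (3.7), $\int(1+u)^jd|G_0|$ is finite for every $j$. Thus every derivative of $\mathcal HG_0$ is bounded for $v\ge1$, and $\mathcal HG_0$ is of type $1/2$ by Lemma 2.3.

In each $A_U$ insert (3.2) and the expansion of $f_U$, and apply Lemma 2.4 with $\kappa=lK/D$, $l\ne0$. For given $U$ and $V$ the first case of that lemma occurs for $O(V/U^{d-1})$ values of $l$, and for none unless $U^{d-1}\ll V$. So $\psi_V\sum_U\mathcal HA_U$ is a sum of packets from a bounded family, and the sum of the absolute values of the coefficients is
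$$\ll\sum_{1\le U\ll V^{1/(d-1)}}U^A\frac V{U^{d-1}}\Big(\frac UV\Big)^{1/2}+\sum_{U\ge1}\sum_{l\ne0}U^A(|l|U^d)^{-B}.$$
The second sum is bounded. The first equals
$$V^{1/2}\sum_UU^{A-(d-1)/2}\,U^{1-d/2}\ll V^{A'}\sum_{U\ge1}U^{1-d/2}\ll V^{A'},$$
since $U$ runs over powers of 2 and $d>2$. This proves (3.8).

As $d-1>1$, finitely many applications of (3.8) show that $g$ is of type $1/2$. Hence $g(v)\ll v^{1/2}$ for large $v$, and by (3.7) the same bound holds for $\sum f_U(v)$. From (3.2) and (3.6) we get $m_n\ll v_n^{3/2-d}$. Therefore
$$a_n=m_nn^{(d-1)/(2d)}\ll n^{1/d-1/2},$$
which finishes the proof. ∎

We remark that the exponent cannot be lowered below $1/(2d)-1/2$. Indeed, the poles of the standard twist [9] force the abscissa of absolute convergence to be at least $(d+1)/(2d)$.

From Theorem 3.1 we obtain

**Corollary 3.3.** *There is a nonzero Dirichlet series of degree $d$ satisfying (1), (2) and (3) if and only if $d=0$, $d=1$ or $d\ge2$.*

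*Proof.* The intervals $0<d<1$ and $1<d<2$ are excluded in [8] and [10] for all nonzero series which satisfy (1) and (3) and converge absolutely for $\Re s>1$. The functions $1$, $\zeta$ and $\zeta^2$ have degrees 0, 1 and 2. Theorem 3.1 supplies the rest. ∎

Conrey and Ghosh [4] also asked which values of $Q$ can occur. By Theorem 3.1, conditions (1), (2) and (3) place no restriction on $Q$ when $d>2$.

## 4. Existence of Euler products.

In this section we assume that, for some $A\ge1$, consecutive primes $p<p'$ satisfy
$$p'-p\ll(\log p)^A.\tag{4.1}$$
Cramér [5] conjectured this with $A=2$. The notation of Section 3 is no longer in force.

**Theorem 4.1.** *Assume (4.1). Let $\gamma$ have degree $d>2$, and let $1/d<\rho<1/2$. If $Q$ is sufficiently large in terms of $\rho$ and the other data of $\gamma$, there are numbers $a_p$ with $|a_p|\le p^{\rho/2}$ such that*
$$F(s)=\prod_p(1+a_pp^{-s})$$
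*continues to an entire function and satisfies (1), (3) and (4). Moreover $\sum|a_n|^2n^{-\rho}$ converges, so $|a_n|\le1$ for all but $O(x^\rho)$ integers $n\le x$.*

Put
$$\eta=\tfrac12-\tfrac1d,\qquad\tau=1-\tfrac1d-\rho,\qquad B=2A+2,$$
and choose $\vartheta$ with $1<\vartheta<\min(2,d\rho)$. Let $X_0$ be large. For $X=X_0,2X_0,4X_0,\dots$ cut $[X,2X)$ into $\lceil X^{1-\eta}\rceil$ equal half-open intervals $I$, and write $X_I=X$. The image $I^*$ of $I$ under $x\mapsto x^{1/d}$ has length $\asymp X^{-1/2}$. Let $I_0=(0,X_0^{1/d})$.

By (4.1) we can choose in each $I$ a set $\mathcal P_I$ of primes which are at least $L=(\log X)^{A+1}$ apart, with $\#\mathcal P_I\asymp X^\eta/L$.

For a sequence $y=(y_I)$, a measure $G$ and a function $g$ we define
$$[y]^2=\sum_I|y_I|^2X_I^{1/2-\rho}(\log X_I)^B,\qquad[G]=\big[(|G|(I^*))_I\big],$$
$$\|g\|^2=\int_0^\infty|g(v)|^2v^{-\vartheta}\,dv.$$
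By Cauchy's inequality and $\vartheta<d\rho$,
$$\int_{I_0}|g|\,dv+[g]\ll\|g\|.\tag{4.2}$$

**Lemma 4.2.** *If $G(I^*)=0$ for every $I$, then $\|\mathcal HG\|\ll|G|(I_0)+[G]$. Here $\mathcal HG$ means the sum of the transforms of the restrictions of $G$ to $I_0$ and to the blocks $[X^{1/d},(2X)^{1/d})$.*

*Proof.* The restriction to $I_0$ is covered by $k(z)\ll\min(1,z^{1/2})$. Let $G_X$ be the restriction to a block, and put $S_X=\sum_{X_I=X}|G|(I^*)^2$.

On the line $\Re w=(1+\vartheta)/2$ the Mellin transform of $\mathcal HG_X$ is $Y(w)\int u^{w-1}d\overline G_X(u)$, and $Y(w)\ll|w|^{-\vartheta/2}$. For the kernel $\sin2\pi z$ the corresponding multiplier is $(2\pi)^{w-1}\Gamma(1-w)\cos(\pi w/2)$, whose modulus is $\asymp|w|^{-\vartheta/2}$ on this line. Let $\Psi$ be the compactly supported primitive of $G_X$. Plancherel's theorem, first for the Mellin and then for the Fourier transform, gives
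$$\|\mathcal HG_X\|^2\ll\int_{\mathbf R}|\widehat G_X(\xi)|^2|\xi|^{-\vartheta}d\xi\ll\int_0^\infty h^{\vartheta-3}\int_{\mathbf R}|\Psi(u+h)-\Psi(u)|^2\,du\,dh.$$
For $h\le X^{-1/2}$ the inner integral is $O(hS_X)$. For larger $h$ it is $O(X^{-1/2}S_X)$, because the hypothesis gives $|\Psi|\le|G|(I^*)$ on $I^*$. Hence
$$\|\mathcal HG_X\|^2\ll X^{(1-\vartheta)/2}S_X\ll X^{\rho-\vartheta/2}[G]^2.$$
Since $\rho<\vartheta/2$, we may sum over $X$. ∎

Given $y$, put $m_p=y_I/\#\mathcal P_I$ for $p\in\mathcal P_I$, and $m_p=0$ for all other primes. Extend $m_n$ multiplicatively to squarefree $n$, and by zero elsewhere. Let $b(y)$ and $c(y)$ be the sums of $m_n\delta_{n^{1/d}}$ over prime $n$ and over composite $n$ respectively. Then $b(y)(I^*)=y_I$ and $[b(y)]=[y]$. Also
$$\sum_p|m_p|^2p^\tau(\log p)^{B/2}\ll[y]^2.\tag{4.3}$$

**Lemma 4.3.** *If $[y],[y']\le R\le1/4$, then $[c(y)-c(y')]\ll R\,[y-y']$.*

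*Proof.* We first show that $[c(y)]\ll1$ when $[y]\le1$. Write a composite $n$ as $lp$, where $p$ is its largest prime factor.

Consider the terms with $l\le p^{\eta/2}$, and fix $l$. An interval $I/l$ containing such a prime has length $\asymp X_I^\eta/l$, which is $\gg(\log p)^{A+1}$. It meets $O(1)$ intervals $I'$. By the spacing of the chosen primes, it contains a proportion $O(l^{\eta-1})$ of each $\mathcal P_{I'}$. Conversely, each $I'$ meets $O(l^{1-\eta})$ of the intervals $I/l$, and $\log X_I\asymp\log X_{I'}$. The terms with this $l$ therefore have norm
$$\ll|m_l|\big(l^{2\eta-2}\,l^{1-\eta}\,l^{1/2-\rho}\big)^{1/2}=|m_l|\,l^{(\tau-1)/2}.$$
The sum of this over $l$ is bounded, by multiplicativity and the estimate
$$\sum_p|m_p|p^{(\tau-1)/2}\ll[y]\Big(\sum_IX_I^{\eta-1}(\log X_I)^{-B}\Big)^{1/2}\ll1.$$

In the other terms $p\le n^{1-\eta/3}$, so $n$ is a product of two factors each at least $n^{\eta/3}$. The logarithm of each prime in use is at least 2, and a product of such numbers is at least their sum. Hence
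$$(\log n)^2\ll\prod_{q\mid n}\log q,$$
where $q$ runs over primes. By Cauchy's inequality on each $I$, and then (4.3), these terms have squared norm
$$\ll\sum|m_n|^2n^\tau(\log n)^B\ll\prod_q\big(1+|m_q|^2q^\tau(\log q)^{B/2}\big)\ll1.$$

Now let $t=[y-y']>0$, and define $z_I=|y_I|/(4R)+|y_I-y_I'|/(2t)$. Then $[z]\le1$ and $2t\le4R\le1$. Expand the masses of $c(y')-c(y)$ as polynomials in $y$ and $y'-y$. The coefficients are nonnegative. Every monomial has degree at least two and contains a coordinate of $y'-y$. Hence $|c(y')-c(y)|\le8Rt\,c(z)$, and the lemma follows. ∎

*Proof of Theorem 4.1.* Fix a small $R$, and then a smaller $R'$, both independent of $Q$. By (4.2), Lemma 4.3 and the contraction principle, for $\|g\|\le R'$ the equations
$$y_I=\int_{I^*}g\,dv-c(y)(I^*)$$
have a unique solution with $[y]\le R$, and it is a Lipschitz function of $g$. The measure
$$G(g)=\delta_1+b(y)+c(y)-g$$
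has total mass zero on every $I^*$. By Lemma 4.2 the map $g\mapsto\mathcal HG(g)$ is bounded and Lipschitz on the ball $\|g\|\le R'$, with constants independent of $Q$.

Put $t=K^{-1/d}$. Replacing $f(v)$ by $tf(t^2v)$ multiplies $\|f\|$ by $t^\vartheta$, which is small when $Q$ is large. A second application of the contraction principle gives $g$ with
$$g(v)=t\,(\mathcal HG(g))(t^2v).$$
Push $G(g)$ and $g\,dv$ forward under $v\mapsto tv$. The second measure becomes the transform of the first, and their sum is $\sum m_n\delta_{v_n}$. By Lemma 2.2 the series with coefficients $a_n=m_nn^{(d-1)/(2d)}$ is entire and satisfies (1) and (3).

By construction this series is $\prod(1+a_pp^{-s})$. Since $|a_n|^2n^{-\rho}=|m_n|^2n^\tau$, the bound (4.3) gives the convergence of $\sum|a_n|^2n^{-\rho}$. It also gives $|a_p|\le p^{\rho/2}$ if $R$ is small enough. Thus (4) holds with $\theta=\rho/2$. ∎

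Weil's explicit formula attaches to each of these functions a positive $L$-datum in the sense of Booker [1]. The growth conditions required there hold because $b_n\ll n^{1/4}$ and $\sum|b_n|^2(\log n)^2/n$ converges. Combining this with the results of [1] and [13] below degree 2, we have

**Corollary 4.4.** *Assume (4.1). The degrees of positive $L$-data are exactly $0$, $1$ and the real numbers $d\ge2$.*

We remark finally that the proof of (3.8) rests on the exact formula (3.2) for an arithmetic progression. We have no substitute for it on the primes, and this is what prevents us from merging Theorems 3.1 and 4.1.
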